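```latex
\documentclass[a4paper,11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75,hcentering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\vect}[1]{\boldsymbol{#1}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\rmax}{r_{\max}}

\title{The Maximum Waring Rank of Ternary Forms}
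\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a complex form of degree $d\ge2$ in three variables, and let
$r(F)$ be its Waring rank.  We prove that
\[
 \max_F r(F)=\left\lfloor\frac{d^2+2d+5}{4}\right\rfloor .
\]
This equality was known for $d\le5$.  For larger $d$ the right-hand side
was a known lower bound, and the best upper bound exceeded it by $d-1$.
The main tool is a rank bound on an arbitrary integral Gorenstein curve.
It follows from a regular completion of a nonreduced decomposition, which
can then be deformed into a reduced one without changing its sum.  The
Pfaffian structure of the apolar ideal supplies a suitable curve, and an
exchange of points on a line treats forms with a short apolar scheme.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Waring rank} $r(F)$ of a complex form $F$ of degree $d$ is the
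least number of $d$th powers of linear forms with sum $F$.  It is the
symmetric rank of the corresponding symmetric tensor.  The rank of a
general form is given by the Alexander--Hirschowitz theorem \cite{AH}.
Special forms can have larger rank, and the polynomial version of Waring's
problem asks for the maximum $\rmax(n,d)$ over all forms of degree $d$ in
$n$ variables.  The values $\rmax(n,2)=n$ and $\rmax(2,d)=d$ are classical.
Apart from these two families, only finitely many values with $d\ge2$,
$n\ge2$ appear to be known; see \cite{BHMT,DP18} for accounts of the problem.

The first open case is that of ternary forms.  Here $\rmax(3,3)=5$ is
classical, and $\rmax(3,4)=7$ is due to Kleppe \cite{Kleppe}.  The value
$\rmax(3,5)=10$ combines an upper bound of De Paris \cite{DP15} with an
example of Buczy\'nski and Teitler \cite{BuT}.  The generic rank is about
$d^2/6$, and Blekherman and Teitler proved that the maximum is at most
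twice the generic rank \cite{BlT}.  Carlini, Catalisano and Geramita showed
that monomials reach rank $\lfloor(d+1)^2/4\rfloor$ \cite{CCG}.  Forms of
rank at least one more were found in odd degree in \cite{BuT} and in even
degree in \cite{DP17}.  De Paris obtained the leading term by arranging
decompositions along lines \cite{DP16}.  To our knowledge, the best general
estimates are therefore
\begin{equation}\label{eq:known}
 \left\lfloor\frac{d^2+2d+5}{4}\right\rfloor\le\rmax(3,d)\le
 \left\lfloor\frac{d^2+6d+1}{4}\right\rfloor .
\end{equation}
The two sides differ by $d-1$, and Buczy\'nski and Teitler ask whether
their lower bound can be improved.  This leaves the following question:
\begin{equation}\label{eq:question}
 \textit{What is $\rmax(3,d)$ for $d\ge6$?}
\end{equation}

We answer \eqref{eq:question} in every degree.  Theorem~\ref{thm:main}
shows that the lower bound in \eqref{eq:known} is the exact value.  It
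rests on Theorem~\ref{thm:curve}, which bounds the rank with respect to an
integral, possibly singular, curve in terms of one apolar Cartier divisor.
On $\PP^1$ that theorem reduces to the upper bound in the theorem of
Sylvester and Comas--Seiguer \cite{CS}.

The method for Theorem~\ref{thm:curve} comes from Li's shifted bound for
the maximum rank of real cubics \cite[Section~6.2]{Li}.  There, a family
of terms in degenerate position is completed to a tuple at which the
differential of the sum map is surjective.  The terms are moved into
transverse position, and the submersion theorem absorbs the resulting
error.  We apply this \emph{regular completion} to a nonreduced divisor on
a curve.  Clifford's inequality controls the number of points needed for
the completion, and this makes the final count exact.

Several other ideas are borrowed.  Buczy\'nski and Micha{\l}ek use regular
decompositions of zero to find the asymptotic maximum rank of three-way
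tensors \cite{BM}.  Adding general points in order to deform a divisor is
analogous to the smoothing of combs in \cite{KMM}.  Our linkage step is a
residue version of the correspondence between secant spaces and line
subbundles of rank-two bundles \cite{LN}.  The structure theorem that we
use for apolar ideals is that of Buchsbaum and Eisenbud \cite{BE}.

Section~\ref{sec:prelim} collects the standard facts that we need, and
Section~\ref{sec:main} states the two theorems and the propositions behind
them.  Section~\ref{sec:curve} proves the bound on curves,
Section~\ref{sec:apolar} constructs the apolar curve, and
Section~\ref{sec:short} treats short apolar schemes.
Section~\ref{sec:assembly} verifies the extremal examples and completes the
proof.  Section~\ref{sec:conclusions} closes with the real problem.

\section{Preliminaries}\label{sec:prelim}

\subsection{Apolarity and faithful supports}

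We work over $\CC$.  The ring $T=\CC[x,y,z]$ acts on $\CC[X_0,X_1,X_2]$ by
differentiation, with $x,y,z$ acting as $\partial/\partial X_0$,
$\partial/\partial X_1$, $\partial/\partial X_2$.  The action is written
$u\circ F$, and $\PP^2=\operatorname{Proj}T$.  A ternary form $F$ of degree
$d$ defines the functional $\varphi_F(u)=u\circ F$ on $T_d$.  Powers of
linear forms correspond to multiples of point evaluations.  Hence $r(F)$ is
the least number of points such that $\varphi_F$ is a linear combination of
the evaluations at these points.  The \emph{apolar ideal} is
\[
 I=F^\perp=\{u\in T:u\circ F=0\}.
\]
For $j\le d$, a form $u\in T_j$ lies in $I$ exactly when
$\varphi_F(uT_{d-j})=0$.  We refer to \cite[Chapter~1]{IK} for these facts.
We call $F$ \emph{binary} if $I$ contains a nonzero linear form.  In that
case $r(F)\le d$ by Sylvester's theorem \cite{CS}.

Let $\cL$ be a line bundle on $\PP^2$ or on a projective curve, and let
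$\varphi\in H^0(\cL)^*$.  A \emph{support} of $\varphi$ is a finite
subscheme $W$ with a functional $\varphi_W$ on $H^0(\cL|_W)$ that induces
$\varphi$.  Such a functional exists exactly when $\varphi$ vanishes on
$H^0(\cI_W\otimes\cL)$.  A support of $F$ means a support of $\varphi_F$.
Thus $W$ supports $F$ exactly when its homogeneous ideal $I_W$ is contained
in $F^\perp$.  A support is \emph{faithful} if no nonzero element of
$\cO_W$ annihilates $\varphi_W$.

\begin{lemma}[Faithful supports]\label{lem:faithful}
Every support $W$ contains a faithful support $W'$, which agrees with $W$
at each point $p$ such that $\cO_{W,p}$ is Gorenstein and $\varphi_W$ is
nonzero on its socle.  A faithful support is Gorenstein, and its functional
generates the dual module.
\end{lemma}

\begin{proof}
Define $W'$ by the annihilator of $\varphi_W$.  Every nonzero ideal of a
local Artinian Gorenstein ring contains the socle, which gives the first
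assertion.  For a faithful support the map $u\mapsto u\varphi_{W'}$ from
$\cO_{W'}$ to the dual module is injective, and hence bijective.
\end{proof}

\subsection{Finite schemes and lines}

Let $L=V(\alpha)$ be a line.  The \emph{residual} $W_1$ of a finite scheme
$W\subset\PP^2$ with respect to $L$ is defined by
$\cI_{W_1}=(\cI_W:\alpha)$.  One has $\deg W=\deg(W\cap L)+\deg W_1$ and
the exact sequence
\begin{equation}\label{eq:residual}
 0\to\cI_{W_1}(j-1)\xrightarrow{\ \alpha\ }\cI_W(j)\to
 \cI_{W\cap L,L}(j)\to0 .
\end{equation}
The next statement is \cite[Lemma~34]{BGI}.

\begin{lemma}[Independent conditions]\label{lem:independent}
Let $j\ge1$, and let $W\subset\PP^2$ be a finite scheme of degree at most
$2j+1$.  Then $H^1(\cI_W(j))\ne0$ if and only if some line meets $W$ in
degree at least $j+2$.
\end{lemma}

\subsection{Residues and Clifford's inequality}

Let $C$ be an integral projective Gorenstein curve of arithmetic genus
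$\gamma$, with dualizing line bundle $\omega$.  Rational sections of
$\omega$ are rational differentials on the normalization.  For such a
section $\eta$, let $\Res_q\eta$ be the sum of its residues at the points
above $q\in C$.  Then $\sum_q\Res_q\eta=0$, and $\eta\in\omega_q$ if and
only if $\Res_q(u\eta)=0$ for all $u\in\cO_{C,q}$ \cite[Chapter~IV]{Serre}.

Consequently, if $\theta$ generates $\omega\otimes\cL^{-1}$ at $q$ and
$0\ne f\in\fm_q$, the pairing
\begin{equation}\label{eq:duality}
 \cL_q/f\cL_q\times\cO_{C,q}/(f)\to\CC,\qquad
 (s,\xi)\mapsto\Res_q\frac{s\xi\theta}{f},
\end{equation}
is perfect.  So an effective Cartier divisor $Z$ with local equations $f_q$
is a faithful support of $\varphi$ if and only if there are local
generators $\theta_q$ of $\omega\otimes\cL^{-1}$ such that
\begin{equation}\label{eq:polar}
 \varphi(s)=\sum_{q\in Z}\Res_q\frac{s\theta_q}{f_q}
 \qquad\text{for all }s\in H^0(\cL).
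\end{equation}

We include the usual proof of Clifford's inequality, because it is needed
for sheaves that are not invertible.

\begin{lemma}[Clifford's inequality]\label{lem:clifford}
Let $\cF$ be a torsion-free sheaf of rank one on $C$ with
$\chi(\cF)\le\gamma+1$.  Let $k\ge0$ be an integer with
$2k\ge\chi(\cF)+\gamma$.  Then $H^0(\cF(-P))=0$ for a set $P$ of $k$
general points.
\end{lemma}

\begin{proof}
A general point lowers $h^0$ by one as long as $h^0$ is positive.  It
therefore suffices to show that $h^0(\cF)\le k$, and we may assume
$h^0(\cF)>0$.  If $h^1(\cF)=0$, then $h^0(\cF)+h^1(\cF)\le\gamma+1$ by
hypothesis.  Otherwise the bilinear map
$H^0(\cF)\times\operatorname{Hom}(\cF,\omega)\to H^0(\omega)$ has no zero
divisors.  It defines a morphism on a product of projective spaces that
pulls $\cO(1)$ back to an ample bundle.  This morphism is finite, so again
$h^0(\cF)+h^1(\cF)\le\gamma+1$.  In both cases
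$2h^0(\cF)\le\chi(\cF)+\gamma+1\le2k+1$.
\end{proof}

\subsection{The Pfaffian resolution}

Let $F\ne0$.  By the Buchsbaum--Eisenbud theorem \cite{BE} (see
\cite[Appendix~B]{IK} for the graded form), $I$ has an odd number $n$ of
minimal generators $\vect f=(f_1,\dots,f_n)$, of degrees $a_1,\dots,a_n$,
and a minimal resolution
\begin{equation}\label{eq:BE}
 0\to T(-d-3)\xrightarrow{\ \vect f^{\mathsf T}}
 \bigoplus_jT(a_j-d-3)\xrightarrow{\ \bA\ }
 \bigoplus_iT(-a_i)\xrightarrow{\ \vect f\ }I\to0 .
\end{equation}
The matrix $\bA$ is alternating, and $f_i=\pm\Pf\bA_{\hat\imath}$, where a
hat denotes deletion of a row and the corresponding column.  The entry
$\bA_{ij}$ has degree $d+3-a_i-a_j$, and it is zero if this number is not
positive.

We use two standard Pfaffian identities.  First, if $f_l\ne0$, then for
distinct $i,j,l$ the $(i,j)$ entry of $\bA_{\hat l}^{-1}$ is
$\pm\Pf\bA_{\hat\imath\hat\jmath\hat l}/f_l$.  Second, for $i\ne j$ there
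is a vector $\vect\zeta^{ij}$ with
\begin{equation}\label{eq:zeta}
 \zeta^{ij}_i=\zeta^{ij}_j=0,\qquad
 \zeta^{ij}_l=\pm\Pf\bA_{\hat\imath\hat\jmath\hat l}\ \ (l\ne i,j),\qquad
 \bA\vect\zeta^{ij}=f_i\vect e_j-f_j\vect e_i .
\end{equation}
Indeed, take the vector of signed Pfaffians of
$\bA_{\hat\imath\hat\jmath}$, which is annihilated by that matrix.  Rows
$j$ and $i$ of $\bA\vect\zeta^{ij}$ are the row expansions of $\pm f_i$ and
$\pm f_j$, and $\vect f\bA=0$ fixes the relative sign.

\section{Main results}\label{sec:main}

The first theorem answers \eqref{eq:question}, and we state after it the
three propositions that imply it.  The second theorem is the estimate on
curves behind the first of those propositions.

\subsection{The maximum rank of ternary forms}

\begin{theorem}[Maximum Waring rank]\label{thm:main}
For every $d\ge2$,
\[
 \rmax(3,d)=\left\lfloor\frac{d^2+2d+5}{4}\right\rfloor .
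\]
\end{theorem}

For an integer $a$, define
\[
 \beta(a)=a(d+1-a)+1 .
\]
The value in Theorem~\ref{thm:main} is $\beta(\lfloor d/2\rfloor+1)$.  We
will use
\begin{equation}\label{eq:beta}
 \beta(a)-\beta(a-1)=d+2-2a,\qquad\beta(a)-\beta(a-2)=2d+6-4a .
\end{equation}
In particular, $\beta$ is nondecreasing for $a\le d/2+1$.

The first proposition gives the upper bound unless $F$ has a short support.

\begin{proposition}[Apolar-curve dichotomy]\label{prop:dichotomy}
Let $F\ne0$ have degree $d\ge3$, and let $2\le a\le d/2+1$.  Suppose that
the linear system $I_a$ is nonzero, has no fixed component, and has an
integral general member.  Then either $r(F)\le\beta(a)$, or $F$ has a
faithful support of degree at most $2a-2$ that meets every line in degree
at most $a$.
\end{proposition}

The second proposition covers the remaining alternative.

\begin{proposition}[Short supports]\label{prop:short}
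Let $d\ge3$ and $1\le a\le d/2+1$.  Suppose that $F$ has a support $W$ of
degree at most $2a$.  If $a\ge2$, suppose also that every line meets $W$ in
degree at most $a$.  Then $r(F)\le\beta(a)$.
\end{proposition}

The third is the known lower bound of \cite{BuT,DP17}, stated with explicit
forms.  We include its short proof for completeness.

\begin{proposition}[Extremal forms]\label{prop:extremal}
Let $d\ge2$ and $c=\lfloor d/2\rfloor$.  The form
\[
 F=X_0X_1^{c-1}X_2^{d-c}+X_1^{2c}X_2^{d-2c}
\]
has rank at least $\beta(c+1)$.
\end{proposition}

\subsection{Rank on an integral curve}

\begin{theorem}[Rank from a Cartier support]\label{thm:curve}
Let $C$ be an integral projective Gorenstein curve of arithmetic genus
$\gamma$, let $\cL$ be a line bundle of degree $\delta$, and put
$m=\delta-2\gamma+2$.  Suppose that $\varphi\in H^0(\cL)^*$ has a faithful
support $W$ that is a Cartier divisor of degree $w\ge1$.  Then $\varphi$ is
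a linear combination of the evaluations at no more than
\[
 R=\max\bigl\{w,\ m-w,\ \lceil\delta/2\rceil+1\bigr\}
\]
smooth points of $C$.
\end{theorem}

\section{The rank bound on an integral curve}\label{sec:curve}

This section proves Theorem~\ref{thm:curve}, whose notation we keep.  A
support of degree between $m/2$ and $R$ will be deformed into a reduced
one.  A shorter support is first exchanged for a support in that range.
Note that
\begin{equation}\label{eq:half}
 \gamma+m/2=\delta/2+1\le R .
\end{equation}

\subsection{Regular completion and transverse deformation}

The first lemma selects the completing points.  It asks for slightly more
than surjectivity of the differential, so that there is room to move the
divisor at each of its points.

\begin{lemma}[Regular completion]\label{lem:completion}
Let $Z$ be an effective Cartier divisor of degree $k$, with local equations
$f_q$, and suppose that $m/2\le k\le R$.  For $q\in Z$, let $\cJ_q$ be the
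ideal sheaf that equals $\cO_C(-2Z)$ away from $q$ and has stalk
$((f_q^2):\fm_q)$ at $q$.  If $P$ is a set of $R-k$ general points, then
\[
 H^0\bigl(\cL\otimes\cJ_q(-P)\bigr)=0\qquad\text{for every }q\in Z .
\]
\end{lemma}

\begin{proof}
The ring $\cO_{C,q}/(f_q^2)$ is Gorenstein, so $\cJ_q/\cO_C(-2Z)$ has
length one.  Hence
\[
 \chi(\cL\otimes\cJ_q)=\delta-2k+2-\gamma=m-2k+\gamma\le\g\mkern0mu
\]
with right-hand side $\gamma$.  By \eqref{eq:half}, we also have
$2(R-k)\ge\delta+2-2k=\chi(\cL\otimes\cJ_q)+\gamma$.  Apply
Lemma~\ref{lem:clifford} to each of the finitely many points $q$.
\end{proof}

\begin{lemma}[Transverse deformation]\label{lem:deformation}
If $\varphi$ has a faithful Cartier support $Z$ of degree $k$ with
$m/2\le k\le R$, then $\varphi$ is a linear combination of the evaluations
at no more than $R$ smooth points.
\end{lemma}

\begin{proof}
Write $\varphi$ as in \eqref{eq:polar}.  Choose $P$ as in
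Lemma~\ref{lem:completion}, in the smooth locus and disjoint from $Z$.  For
$q\in Z$, choose a finite-dimensional complement $\Xi_q$ to $(f_q^2)$ in
$\cO_{C,q}$.  Let $U_q$ be a union of small coordinate discs in the
normalization, centered at the points above $q$.  We take the discs
disjoint from one another and from $P$.  We also take them so small that
the elements of $\Xi_q$ are holomorphic on them and that, away from the
centers, $C$ is smooth and $f_q,\theta_q$ are holomorphic and nonzero.  For
$\xi\in\bigoplus_q\Xi_q$ near zero and $c\in\CC^P$, define
$\Phi(\xi,c)\in H^0(\cL)^*$ by
\[
 \Phi(\xi,c)(s)=\sum_{q\in Z}\frac1{2\pi i}\int_{\partial U_q}
 \frac{s\theta_q}{f_q+\xi_q}+\sum_{p\in P}c_p\,s(p).
\]
The map $\Phi$ is holomorphic, $\Phi(0,0)=\varphi$, and its differential at
the origin is
\[
 D\Phi(\xi,c)(s)=-\sum_{q\in Z}\Res_q\frac{s\xi_q\theta_q}{f_q^2}
 +\sum_{p\in P}c_p\,s(p).
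\]

Fix $q\in Z$, and let $H_q$ be the hyperplane $\xi_q(q)=0$.  Suppose that a
section $s$ is annihilated by $D\Phi(H_q)$.  Then $s$ vanishes on $P$.  By
the duality \eqref{eq:duality}, it is divisible by $f_{q'}^2$ at each
$q'\in Z\setminus\{q\}$, and $\fm_qs\subseteq f_q^2\cL_q$.  Thus
$s\in H^0(\cL\otimes\cJ_q(-P))=0$.  So $D\Phi$ is surjective already on
$H_q$, and consequently $\ker D\Phi\not\subseteq H_q$.

By the submersion theorem, the fiber $\Phi^{-1}(\varphi)$ is a manifold
near the origin, with tangent space $\ker D\Phi$.  Choose a holomorphic arc
$(\xi(\tau),c(\tau))$ in the fiber, starting at the origin, whose tangent
vector lies in none of the $H_q$.  Then $\xi_q(\tau)=\tau u_q(\tau)$, where
$u_q(0)$ is a unit at $q$.

Consider one disc of $U_q$, with coordinate $v$, and write
$f_q=v^\mu\varepsilon(v)$ with $\mu\ge1$ and $\varepsilon(0)\ne0$.  For
small $\tau\ne0$, Rouch\'e's theorem gives exactly $\mu$ zeros of
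$f_q+\tau u_q(\tau)$ in the disc.  They tend to the center as $\tau\to0$,
and $|v|^\mu$ is comparable to $|\tau|$ at each of them.  In particular
they are nonzero.  The $v$-derivative at such a zero is
$\mu v^{\mu-1}\varepsilon(0)+O(|v|^\mu)\ne0$, so the zeros are simple.  The
integers $\mu$, over all discs, add up to $k$.

For small $\tau\ne0$, the function $f_q+\xi_q(\tau)$ is a unit at $q$.  The
integrand therefore lies in $\omega_q$, and its residues at the centers sum
to zero.  Each of the $k$ simple zeros contributes a multiple of a point
evaluation.  Hence $\varphi=\Phi(\xi(\tau),c(\tau))$ is a combination of at
most $k+|P|=R$ evaluations at smooth points.
\end{proof}

\subsection{Linkage of a short divisor}

\begin{lemma}[Linkage]\label{lem:linkage}
If $w<m/2$, then $\varphi$ has a faithful Cartier support $Z$ with
$m-w\le\deg Z\le R$.
\end{lemma}

\begin{proof}
Put $\cM=\cL\otimes\omega^{-1}$, which has degree $m$.  The line bundle
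$\cF=\omega\otimes\cM^{-1}(2W)$ satisfies
$\chi(\cF)=\gamma-1-m+2w\le\gamma+1$.  The integer $k=R-(m-w)$ is
nonnegative, and \eqref{eq:half} gives
$2k\ge2\gamma-m+2w\ge\chi(\cF)+\gamma$.  By Lemma~\ref{lem:clifford} and
Serre duality, $H^1(\cM(E-2W))=0$ for a set $E$ of $k$ general points.
Therefore $H^0(\cM(E))\to H^0(\cM|_{2W})$ is surjective.

Write $\varphi$ as in \eqref{eq:polar}, with support $W$.  Choose
$h\in H^0(\cM(E))$ such that, at each $q\in W$,
\[
 h=\theta_q^{-1}(f_q+f_q^2v_q)\qquad\text{for some }v_q\in\cO_{C,q}.
\]
Then $1/h-\theta_q/f_q=-\theta_qv_q/(1+f_qv_q)$ is regular at $q$.  As a
rational section of $\cM$, the section $h$ has divisor $W+Z-E'$.  Here
$0\le E'\le E$, and $Z$ is an effective Cartier divisor disjoint from $W$
and $E'$.  Thus $\deg Z=m-w+\deg E'$ lies between $m-w$ and $R$.

For $s\in H^0(\cL)$, the rational section $s/h$ of $\omega$ is regular
outside $W\cup Z$.  The residue theorem gives
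\[
 \varphi(s)=\sum_{q\in W}\Res_q\frac sh=-\sum_{q\in Z}\Res_q\frac sh .
\]
At each point of $Z$, the section $-1/h$ is a generator of
$\omega\otimes\cL^{-1}$ divided by a local equation of $Z$.  By
\eqref{eq:polar}, the support $Z$ is faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
If $w\ge m/2$, apply Lemma~\ref{lem:deformation} to $W$.  Otherwise apply
it to the divisor of Lemma~\ref{lem:linkage}, whose degree is at least
$m-w>m/2$.
\end{proof}

\section{Apolar curves and Cartier supports}\label{sec:apolar}

This section proves Proposition~\ref{prop:dichotomy} and shows when its
hypotheses hold.  Throughout, $F\ne0$ has degree $d\ge3$ and $I=F^\perp$.
The difficulty is that a general curve in $I_a$ may be singular at the base
points of $I_a$, where a support need not be Cartier.

\subsection{Faithfulness at a base point}

For a point $p$, choose coordinates with $p=V(y,z)$.  If the forms $g,h$
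vanish at $p$, write $g=g_1y+g_2z$ and $h=h_1y+h_2z$ with homogeneous
coefficients, and put $\Delta=g_1h_2-g_2h_1$.  Then
\begin{equation}\label{eq:Delta}
 y\Delta=h_2g-g_2h,\qquad z\Delta=g_1h-h_1g .
\end{equation}

\begin{lemma}[Nonvanishing determinant]\label{lem:determinant}
Let $1\le t\le t'$ with $t+t'=d+1$.  Suppose that $I_{t'}\ne0$ and that all
its members vanish at $p$.  Then there are $g\in I_t$ and $h\in I_{t'}$
such that $\varphi_F(x\Delta)\ne0$ for every choice of $g_1,g_2,h_1,h_2$.
In particular, $I_t\ne0$.
\end{lemma}

\begin{proof}
Use the resolution \eqref{eq:BE}.  Call an index $i$ \emph{low} if
$a_i\le t$ and \emph{high} if $a_i>t'$.  Let $n_0$ and $n_1$ be the numbers
of low and high indices.  If $j$ is high and $i$ is not low, then
$d+3-a_i-a_j\le0$, so $\bA_{ij}=0$.  Thus the high columns of $\bA$ have
nonzero entries only in the low rows.

Over the fraction field of $T$, the only relation among the columns of
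$\bA$ is given by $\vect f$, and it involves every column.  Since
$I_{t'}\ne0$, not all indices are high.  The high columns are therefore
independent, and $n_0\ge n_1$.

The ideal $I$ has no zero in $\PP^2$, so $f_l(p)\ne0$ for some $l$.  This
index is high, and $\bA_{\hat l}(p)$ is invertible.  The $n_0$ low rows of
its inverse are independent.  They cannot have all their nonzero entries in
the $n_1-1$ high columns other than $l$.  Hence there are a low index $i$
and a non-high index $j$ for which the $(i,j)$ entry of the inverse is
nonzero.  The inverse is alternating, so $i\ne j$, and
$\Pf\bA_{\hat\imath\hat\jmath\hat l}(p)\ne0$.  Thus
$\vect\zeta^{ij}(p)\ne0$.

Set $\vect u=x^{t-a_i}\vect e_i$ and $\vect v=x^{t'-a_j}\vect e_j$, and let
$g=\vect f\vect u$ and $h=\vect f\vect v$.  By \eqref{eq:zeta},
\begin{equation}\label{eq:first-lift}
 g\vect v-h\vect u=\bA\bigl(x^{d+1-a_i-a_j}\vect\zeta^{ij}\bigr).
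\end{equation}
Suppose that $\varphi_F(x\Delta)=0$ for some choice of coefficients.  The
forms $y\Delta$ and $z\Delta$ lie in $I$ by \eqref{eq:Delta}, so
$\Delta\in I$.  Write $\Delta=\vect f\vect w$ with $\vect w$ homogeneous.
By \eqref{eq:Delta} and the exactness of \eqref{eq:BE}, there are
homogeneous vectors $\vect\xi_1,\vect\xi_2$ with
\[
 y\vect w-h_2\vect u+g_2\vect v=\bA\vect\xi_1,\qquad
 z\vect w+h_1\vect u-g_1\vect v=\bA\vect\xi_2 .
\]
Eliminating $\vect w$ gives
$g\vect v-h\vect u=\bA(z\vect\xi_1-y\vect\xi_2)$.  This identity and
\eqref{eq:first-lift} have degree $d+1$ in the grading of \eqref{eq:BE},
and $\bA$ is injective in degrees below $d+3$.  Therefore
\[
 x^{d+1-a_i-a_j}\vect\zeta^{ij}=z\vect\xi_1-y\vect\xi_2 .
\]
Evaluation at $p$ contradicts $\vect\zeta^{ij}(p)\ne0$.
\end{proof}

\subsection{Integral apolar curves}

The determinant also excludes fixed components in the middle degree.

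\begin{lemma}[The middle linear system]\label{lem:middle}
Let $a=\lfloor d/2\rfloor+1$.  Then $\dim I_a\ge a+1$, and $I_a$ has no
fixed component.
\end{lemma}

\begin{proof}
The space $I_a$ is the kernel of a map from $T_a$ to the forms of degree
$d-a\le a-1$.  Hence $\dim I_a\ge\binom{a+2}2-\binom{a+1}2=a+1$.

Suppose that an irreducible form $\rho$ divides every member of $I_a$.  Put
$t=d+1-a\le a$.  Since $T_{a-t}I_t\subseteq I_a$, it divides every member
of $I_t$ too.  Choose $p\in V(\rho)$, write $\rho=\rho_1y+\rho_2z$, and
take $g,h$ from Lemma~\ref{lem:determinant} with $t'=a$.  The choice
$g_i=\rho_ig/\rho$, $h_i=\rho_ih/\rho$ gives $\Delta=0$, a contradiction.
\end{proof}

\begin{lemma}[Integrality]\label{lem:integral}
Let $2\le a\le d$, and suppose that $I_a$ is nonzero and has no fixed
component.  If the general member of $I_a$ is not integral, then
$\dim I_a\le a$.  If moreover $a=2$, then $r(F)\le\beta(2)=2d-1$.
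\end{lemma}

\begin{proof}
We use Bertini's two theorems \cite{Kleiman}.  The general member is smooth
off the finite base locus, and hence reduced.  If it is reducible, then the
system is composed with a pencil.  That is, $I_a$ consists of forms of some
degree $j\ge2$ in two forms $u,v$ of degree $a/j$.  Thus
$\dim I_a\le j+1\le a+1$, and equality forces $I_a=\CC[y,z]_a$ in suitable
coordinates.

In the case of equality, the fat point $V((y,z)^a)$ supports $F$.  It is
not Gorenstein, so Lemma~\ref{lem:faithful} gives a proper subscheme $W$
that supports $F$.  The fat point imposes independent conditions in degree
$a$.  Hence $(I_W)_a\subseteq I_a$ is strictly larger than $\CC[y,z]_a$, a
contradiction.

Now let $a=2$.  Then $I_2$ is a pencil of binary quadrics without common
root, so we may assume $I_2=\langle y^2,z^2\rangle$.  It follows that
$F=X_0^{d-2}(\lambda X_1X_2+X_0\ell)$ with $\ell$ linear.  If $\lambda=0$,
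then $F$ is binary.  Otherwise a linear change of variables gives
$F=X_0^{d-2}X_1X_2+\kappa X_0^d$.  The first term is supported on the
$2d-2$ distinct points $V(y^2-z^2,\,x^{d-1}-z^{d-1})$.  Thus $r(F)\le2d-1$.
\end{proof}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Put $t=d+1-a$, so that $t\ge a-1$ and $\beta(a)=at+1$.  Let $B$ be the
finite base locus of $I_a$.  For general $g\in I_a$, the curve $C=V(g)$ is
integral and smooth off $B$.  Since $H^0(\cO_C(d))=T_d/gT_{d-a}$, the
functional $\varphi_F$ descends to $H^0(\cO_C(d))$.  We first show that it
has a faithful Cartier support $W\subset C$ of degree $w\le at+1$.

\smallskip
\noindent\emph{The case $I_t\ne0$.}
Choose $(g,h)$ general in $I_a\times I_t$.  Then $g$ does not divide $h$.
This is clear for $t<a$, and for $t\ge a$ it holds because $I_t$ has no
fixed component.  The complete intersection $\Gamma=V(g,h)$ is a Cartier
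divisor of degree $at$ on $C$, and it supports $F$.

Let $p\in B$.  If $p$ is not a base point of $I_t$, then $p\notin\Gamma$ by
generality.  Otherwise $p$ is a base point of both systems.  Fix linear
choices $g\mapsto(g_1,g_2)$ and $h\mapsto(h_1,h_2)$.  Then
$\varphi_F(x\Delta)$ is a bilinear form on $I_a\times I_t$.  It is nonzero
by Lemma~\ref{lem:determinant}, applied to the degrees $a,t$ in increasing
order.  Hence it is nonzero at our general pair.  By \eqref{eq:Delta}, the
restriction of $x\Delta$ to $\Gamma$ is annihilated by $y$ and $z$.  It
therefore vanishes away from $p$ and lies in the socle at $p$.  So the
functional on $\Gamma$ is nonzero on the socle at $p$.

Lemma~\ref{lem:faithful} now gives a faithful support $W\subseteq\Gamma$
that agrees with $\Gamma$ at all points of $B$.  It is Cartier at these
points because $\Gamma$ is, and elsewhere because $C$ is smooth.  Its
degree is at most $at$.

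\smallskip
\noindent\emph{The case $I_t=0$.}
Since $I_a\ne0$, we have $t=a-1$ and $d=2t$.  Lemma~\ref{lem:determinant}
shows that $B$ is empty, so $C$ is smooth.  Fix $q\in C$.  As
$\omega=\cO_C(a-3)$, we have $H^1(\cO_C(t))=0$, and therefore
$h^0(\cO_C(t)(q))>h^0(\cO_C(t)(-q))$.  Hence some nonzero
$\sigma\in H^0(\cO_C(t)(q))$ satisfies
\[
 \varphi_F(\sigma\sigma')=0\qquad
 \text{for all }\sigma'\in H^0(\cO_C(t)(-q)).
\]
This says that the zero divisor of $\sigma$, of degree $at+1$, supports
$\varphi_F$.  Let $W$ be a faithful support contained in it.

\smallskip
\noindent\emph{Conclusion.}
The support $W$ is nonempty because $F\ne0$.  For $\cL=\cO_C(d)$, the
numbers in Theorem~\ref{thm:curve} are
\[
 \delta=ad,\qquad m=ad-a(a-3)=at+2a .
\]
Since $d\le2t$, we have $\lceil\delta/2\rceil+1\le at+1$.  If $w\ge2a-1$,
then also $m-w\le at+1$, and Theorem~\ref{thm:curve} gives $r(F)\le at+1$.
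Otherwise $w\le2a-2$.  The scheme $W$ lies on an integral curve of degree
$a\ge2$, so it meets each line in degree at most $a$.
\end{proof}

\section{Forms with a short support}\label{sec:short}

This section proves Proposition~\ref{prop:short} by induction on $a$.  The
only obstacle to lowering $a$ is a line that meets the support in degree
$a$.  We remove it at a controlled cost.

\subsection{Exchange of points on a line}

\begin{lemma}[Line exchange]\label{lem:exchange}
Let $3\le a\le d/2+1$.  Let $W$ be a faithful support of $F$ of degree at
most $2a-2$ that meets every line in degree at most $a$.  Suppose that
$\deg(W\cap L)=a$ for a line $L=V(\alpha)$, and let $W_1$ be the residual.
Then there is a form $F'$ with
\[
 r(F-F')\le d+4-2a
\]
and with a support $W'$ that has residual $W_1$ and satisfies
$\deg(W'\cap L)=a-2$.
\end{lemma}

\begin{proof}
Put $e=d+2-a\ge a$ and $Y=W_1\cap L$.  We have
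$\deg Y\le\deg W_1\le a-2$.  Lemma~\ref{lem:independent} gives
\[
 H^1(\cI_W(e))=0,\qquad H^1(\cI_{W_1}(e-1))=0 .
\]

The forms of degree $a-2$ on $L$ span a hyperplane in
$H^0(\cO_{W\cap L}(a-2))$.  Let $\psi$ be a nonzero functional that
vanishes on this hyperplane.  Every proper subscheme of $W\cap L$ imposes
independent conditions in degree $a-2$.  Hence $\psi$ factors through no
such subscheme, and $\cO_W\psi$ has length $a$.

Regard $\psi$ as a functional on $H^0(\cO_W(a-2))$.  Since $\varphi_W$
generates the dual module and $e+(a-2)=d$, we can write
$\psi=\bar g\varphi_W$ with $\bar g\in H^0(\cO_W(e))$.  Lift $\bar g$ to
$g_0\in T_e$.  As $\psi$ vanishes on $T_{a-2}$, we have $g_0\in I$.  From
$\alpha\psi=0$ and faithfulness we obtain $\alpha\bar g=0$, that is,
$g_0\in I_{W_1}$.  The ideal generated by $\bar g$ is isomorphic to
$\cO_W\psi$.  It thus has length $a$, which is the length of
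$\cI_{W_1}/\cI_W$.  Therefore
\begin{equation}\label{eq:generate}
 \cI_{W_1}=\cI_W+(g_0).
\end{equation}

By \eqref{eq:residual}, the space $(I_W)_e$ restricts to the complete
system of forms of degree $e$ on $L$ that vanish on $W\cap L$.  Since
$e\ge a$, these forms generate $\cI_{W\cap L,L}$.  By \eqref{eq:generate},
the restriction of $\CC g_0+(I_W)_e$ to $L$ has base divisor exactly $Y$.
A general member $g$ of this space therefore lies in $I\cap I_{W_1}$ and
cuts a divisor $Y+P$ on $L$, with $P$ reduced and disjoint from $Y$.

Define a finite scheme $\widetilde W$ by
$\cI_{\widetilde W}=\alpha\cI_{W_1}+(g)$.  Then $\widetilde W\cap L=Y+P$.
Its residual is $W_1$, because $g\in I_{W_1}$ and $\alpha$ does not divide
$g$.  Any $u\in(I_{\widetilde W})_d$ restricts on $L$ to a multiple of $g$.
Thus $u=gv+\alpha u'$, where necessarily $u'\in I_{W_1}$.  Both $g$ and
$\alpha u'\in I_W$ belong to $I$.  Hence $\widetilde W$ supports $F$.

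The points of $P$ lie outside $W_1$, so they are reduced components of
$\widetilde W$.  Their number is $e-\deg Y\ge d+4-2a$.  Remove $d+4-2a$ of
them from $\widetilde W$, and subtract the corresponding powers from $F$.
This gives $W'$ and $F'$, with $\deg(W'\cap L)=e-(d+4-2a)=a-2$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
We may assume $F\ne0$.  If $a=1$, then $W$ lies on a line, so $F$ is binary
and $r(F)\le d<\beta(1)$.  Let $a\ge2$, and assume the assertion for
smaller values.

We claim that $(I_W)_a$ has no fixed component.  Otherwise choose a point
$q\notin W$ on such a component.  The scheme $W\cup\{q\}$ has degree at
most $2a+1$ and imposes dependent conditions in degree $a$.  By
Lemma~\ref{lem:independent}, some line meets $W$ in degree at least $a+1$,
contrary to the hypothesis.

It follows that $I_a$ has no fixed component.  Its dimension is at least
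$\binom{a+2}2-2a$, which is positive for $a=2$ and at least $a+1$ for
$a\ge3$.  By Lemma~\ref{lem:integral}, either $r(F)\le\beta(a)$ already, or
the general member of $I_a$ is integral.  In the second case we apply
Proposition~\ref{prop:dichotomy}.  We may thus assume that $W$ is faithful,
has degree at most $2a-2$, and meets every line in degree at most $a$.

If $a=2$, or if every line meets $W$ in degree at most $a-1$, then
induction gives $r(F)\le\beta(a-1)\le\beta(a)$.  Otherwise $a\ge3$, and
Lemma~\ref{lem:exchange} applies to some line $L=V(\alpha)$.  The support
$W'$ of $F'$ has degree $a-2+\deg W_1\le2(a-2)$.  For a line $L'\ne L$, the
residual of $W'\cap L'$ is contained in $W_1\cap L'$, so
\[
 \deg(W'\cap L')\le1+\deg(W_1\cap L').
\]
The right-hand side is at most $a-2$ unless $W_1\subset L'$.

Suppose first that $a\ge4$ and that $W_1$ lies on a line
$L'=V(\alpha')\ne L$.  Then $\alpha\alpha'\in I$, so $F$ is a sum of two
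binary forms and $r(F)\le2d$.  Since $d\ge2a-2\ge6$, we have
$2d\le4d-11=\beta(4)\le\beta(a)$.

In all other cases, $F'$ and $W'$ satisfy the hypotheses for $a-2$; recall
that there is no condition on lines when $a-2=1$.  Induction and
\eqref{eq:beta} give
\[
 r(F)\le\beta(a-2)+d+4-2a=\beta(a)-(d+2-2a)\le\beta(a).\qedhere
\]
\end{proof}

\section{Extremal forms and the maximum rank}\label{sec:assembly}

\subsection{The lower bound}

The proof counts the points off a line, following \cite{CCG,BuT,DP17}.

\begin{proof}[Proof of Proposition~\ref{prop:extremal}]
Put $G=x\circ F=X_1^{c-1}X_2^{d-c}$.  The ideal
$G^\perp=(x,y^c,z^{d-c+1})$ has colength $N=c(d-c+1)$.  The claimed bound
is $N+1$ for $d=2c$ and $N+2$ for $d=2c+1$.

Let $Z$ be a reduced support of $F$, and let $Z'$ be the set of its points
with $x\ne0$.  Write $F=F_1+K$, where $F_1$ is supported on $Z'$ and
$K\in\CC[X_1,X_2]$ is supported on $Z\setminus Z'$.  Then $x\circ F_1=G$,
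so the ideal $J=I_{Z'}+(x)$ lies in $G^\perp$.  Since $x$ is a
nonzerodivisor modulo $I_{Z'}$,
\begin{equation}\label{eq:count}
 |Z'|=\dim T/J=N+\dim G^\perp/J .
\end{equation}
Suppose that $y^cu\in J$ for a form $u\in\CC[y,z]$.  Then some $y^cu+xv$
annihilates $F_1$.  Applying $y^c$ and using $y^c\circ G=0$, we obtain
$y^{2c}u\circ F_1=0$, that is,
\begin{equation}\label{eq:obstruction}
 u\circ\bigl((2c)!\,X_2^{d-2c}-y^{2c}\circ K\bigr)=0 .
\end{equation}

Let $d=2c$, and suppose that $|Z|\le N$.  By \eqref{eq:count}, we have
$K=0$ and $J=G^\perp$.  Then \eqref{eq:obstruction} fails for $u=1$.

Let $d=2c+1$, and suppose that $|Z|\le N+1$.  If $K=0$, then
\eqref{eq:obstruction} fails for both $u=1$ and $u=z$.  Thus
$\dim G^\perp/J\ge2$, contrary to \eqref{eq:count}.  If $K\ne0$, then
$J=G^\perp$ and $K=(\mu X_1+\nu X_2)^d$.  For $u=1$, equation
\eqref{eq:obstruction} becomes $(2c)!\,X_2=d!\,\mu^{2c}(\mu X_1+\nu X_2)$.
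The coefficient of $X_1$ forces $\mu=0$, a contradiction.
\end{proof}

\subsection{Assembly of the bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $a=\lfloor d/2\rfloor+1$.  Proposition~\ref{prop:extremal} gives
$\rmax(3,d)\ge\beta(a)$.  For $d=2$, the reverse inequality is the bound
$3$ for the rank of a quadric in three variables.

Let $d\ge3$ and $F\ne0$.  By Lemmas~\ref{lem:middle}
and~\ref{lem:integral}, the system $I_a$ has no fixed component and its
general member is integral.  By Proposition~\ref{prop:dichotomy}, either
$r(F)\le\beta(a)$, or $F$ satisfies the hypotheses of
Proposition~\ref{prop:short}, which gives the same bound.  Finally,
\[
 \beta(a)=\left\lfloor\frac{(d+1)^2}4\right\rfloor+1
 =\left\lfloor\frac{d^2+2d+5}4\right\rfloor .\qedhere
\]
\end{proof}

\begin{remark}[Comparison with earlier bounds]
The first previously undetermined values are as follows.
\[
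\begin{array}{l|ccccc}
 d&6&7&8&9&10\\ \hline
 \text{upper bound of \cite{DP16}}&18&23&28&34&40\\
 \rmax(3,d)&13&17&21&26&31
\end{array}
\]
The proof does not use the known results for $d=3,4,5$, and it recovers the
values $5$, $7$ and $10$.
\end{remark}

\section{Conclusions}\label{sec:conclusions}

We have determined the maximum Waring rank of complex ternary forms in
every degree.  It exceeds the largest rank of a ternary monomial by exactly
one.  For fixed $d$ this is a first-order statement, so it holds over every
algebraically closed field of characteristic zero.

The argument does not give the real maximum.  The zeros produced in
Lemma~\ref{lem:deformation} need not be real, even when the curve and the
functional are real.  The following question is therefore left open.

\begin{problem}
What is the maximum real Waring rank of a real ternary form of degree $d$?
\end{problem}

\begin{thebibliography}{99}

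\bibitem{AH} J.~Alexander and A.~Hirschowitz, \emph{Polynomial
interpolation in several variables}, J. Algebraic Geom. 4 (1995), 201--222.

\bibitem{BGI} A.~Bernardi, A.~Gimigliano and M.~Id\`a, \emph{Computing
symmetric rank for symmetric tensors}, J. Symbolic Comput. 46 (2011),
34--53.

\bibitem{BlT} G.~Blekherman and Z.~Teitler, \emph{On maximum, typical and
generic ranks}, Math. Ann. 362 (2015), 1021--1031.

\bibitem{BE} D.~A. Buchsbaum and D.~Eisenbud, \emph{Algebra structures for
finite free resolutions, and some structure theorems for ideals of
codimension 3}, Amer. J. Math. 99 (1977), 447--485.

\bibitem{BHMT} J.~Buczy\'nski, K.~Han, M.~Mella and Z.~Teitler, \emph{On
the locus of points of high rank}, Eur. J. Math. 4 (2018), 113--136.

\bibitem{BM} J.~Buczy\'nski and M.~Micha{\l}ek, \emph{The asymptotics of
maximal rank of three-way tensors}, arXiv:2611.34052 (2026).

\bibitem{BuT} J.~Buczy\'nski and Z.~Teitler, \emph{Some examples of forms
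of high rank}, Collect. Math. 67 (2016), 431--441.

\bibitem{CCG} E.~Carlini, M.~V. Catalisano and A.~V. Geramita, \emph{The
solution to the Waring problem for monomials and the sum of coprime
monomials}, J. Algebra 370 (2012), 5--14.

\bibitem{CS} G.~Comas and M.~Seiguer, \emph{On the rank of a binary form},
Found. Comput. Math. 11 (2011), 65--78.

\bibitem{DP15} A.~De Paris, \emph{Every ternary quintic is a sum of ten
fifth powers}, Internat. J. Algebra Comput. 25 (2015), 607--631.

\bibitem{DP16} A.~De Paris, \emph{The asymptotic leading term for maximum
rank of ternary forms of a given degree}, Linear Algebra Appl. 500 (2016),
15--29.

\bibitem{DP17} A.~De Paris, \emph{High-rank ternary forms of even degree},
Arch. Math. 109 (2017), 505--510.

\bibitem{DP18} A.~De Paris, \emph{Seeking for the maximum symmetric rank},
Mathematics 6 (2018), article 247.

\bibitem{IK} A.~Iarrobino and V.~Kanev, \emph{Power Sums, Gorenstein
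Algebras, and Determinantal Loci}, Lecture Notes in Math. 1721, Springer,
1999.

\bibitem{Kleiman} S.~L. Kleiman, \emph{Bertini and his two fundamental
theorems}, Rend. Circ. Mat. Palermo (2) Suppl. 55 (1998), 9--37.

\bibitem{Kleppe} J.~Kleppe, \emph{Representing a homogenous polynomial as a
sum of powers of linear forms}, Master's thesis, University of Oslo, 1999.

\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally
connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.

\bibitem{LN} H.~Lange and M.~S. Narasimhan, \emph{Maximal subbundles of
rank two vector bundles on curves}, Math. Ann. 266 (1983), 55--72.

\bibitem{Li} J.~Li, \emph{Upper bounds on the Comon rank gap of real
symmetric third-order tensors}, arXiv:2610.14002 (2026).

\bibitem{Serre} J.-P. Serre, \emph{Algebraic Groups and Class Fields},
Grad. Texts in Math. 117, Springer, 1988.

\end{thebibliography}

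\end{document}
```

Correction to the source above: in the proof of the lemma "Regular completion", the display and the four words after it should read

```latex
\[
 \chi(\cL\otimes\cJ_q)=\delta-2k+2-\gamma=m-2k+\gamma\le\gamma .
\]
```

with the proof continuing at "By \eqref{eq:half}".
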